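\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\pp}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cyl}{\omega_{\mathrm{cyl}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Calabi-Yau metrics without a model at infinity]{Existence and uniqueness of complete Calabi-Yau metrics without a model at infinity}
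\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact K\"ahler manifold with semipositive anticanonical bundle, and let $D$ be an irreducible anticanonical divisor such that $(M,D)$ is purely log terminal. We show that the restriction of every K\"ahler class to $M\setminus D$ contains a complete Calabi-Yau metric, which is characterized by the growth of its potential. When $D$ is smooth with ample normal bundle, uniqueness holds even among metrics that exceed the Calabi model by a superpolynomial factor. This answers a question of Y.~Chen.
\end{abstract}
\maketitle

\section{Introduction}

Yau's solution of the Calabi conjecture \cite{Yau} puts a Ricci-flat metric in every K\"ahler class of a compact K\"ahler manifold with trivial canonical bundle. Tian and Yau \cite{TY} found a non-compact counterpart on the complement $X$ of a smooth anticanonical divisor $D=\{S=0\}$ in an $n$-dimensional Fano manifold $M$. With $t=-\log|S|^2$, their metric approaches the Calabi model $\frac{n}{n+1}\ddb t^{(n+1)/n}$ at infinity. Hein-Sun-Viaclovsky-Zhang \cite{HSVZ} extended the construction to compactly supported classes when only the normal bundle $N_D$ is ample.

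The general class was treated by Chen \cite{Chen}. Let $H^2_+(X)$ be the set of $\kk\in H^2(X,\RR)$ with $\int_Y\kk^{\dim Y}>0$ for all irreducible compact analytic sets $Y\subset X$ of positive dimension. Suppose that $n\geqslant3$, that $D$ is smooth and that $N_D$ is ample. Then by \cite[Theorems 1.3 and 1.5]{Chen} each $\kk\in H^2_+(X)$ contains a Calabi-Yau metric $\omega$ which converges to the Calabi model at the rate $t^{-1/n}$, and no other Calabi-Yau metric in $\kk$ converges to $\omega$ at a polynomial rate. Song \cite{Song} recently proved existence when $n=3$ and $D$ is a smooth K3 surface with nef and big normal bundle. When $N_D$ is numerically trivial there are the asymptotically cylindrical metrics of \cite{TY,HHN,CW}.

Each of these constructions perturbs an accurate model of the end. We give one that needs no model, and so applies in the following setting.

\begin{definition}\label{setting}
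Let $M$ be a compact connected K\"ahler manifold of dimension $n\geqslant2$, and let $D=\{S=0\}\in|-K_M|$ be reduced and irreducible. Put $X=M\setminus D$, $\Omega=S^{-1}$ and $\mu=i^{n^2}\Omega\wedge\overline\Omega$. We call $(M,D)$ \emph{admissible} if
\begin{enumerate}
\item $-K_M$ has a smooth Hermitian metric $h$ with curvature form $\theta\geqslant0$;
\item $(M,D)$ is purely log terminal: on a log resolution $\pi:M'\to M$ which is an isomorphism outside $\Sing D$, the only pole of $\pi^*\Omega$ is the strict transform $D'$ of $D$.
\end{enumerate}
\end{definition}

Condition (1) holds if $-K_M$ is semiample, in particular on every weak Fano manifold. Condition (2) holds if $D$ is smooth. For projective $M$ it says that $D$ is normal with canonical singularities \cite[Theorem 5.50]{KM}.

Let $t=-\log|S|_h^2$, so that $\ddb t=\theta$ on $X$. Let $\nu=\max\{k:c_1(M)^k\neq0\}\in\{1,\dots,n\}$ be the numerical dimension of $-K_M$. Given a K\"ahler form $\beta$ on $M$, put
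\[
P(q)=\int_M(\beta+q\theta)^n,\qquad \kappa=2\pi\int_{D\setminus\Sing D}i^{(n-1)^2}\operatorname{Res}\Omega\wedge\overline{\operatorname{Res}\Omega}.
\]
The polynomial $P$ has degree $\nu$, and $\kappa$ is finite by (2). Fix a smooth convex nondecreasing function $\psi$ on $\RR$ with
\begin{equation}\label{psi}
P(\psi'(x))=\kappa x\qquad\text{for large }x.
\end{equation}
It grows like $x^{1+1/\nu}$. Our main theorem is as follows.

\begin{theorem}\label{main}
Let $(M,D)$ be admissible. For every K\"ahler form $\beta$ on $M$ there is a complete K\"ahler metric $\omega=\beta+\ddb\phi$ on $X$ with $\omega^n=\mu$. Its potential satisfies
\begin{equation}\label{asymp}
\phi=\psi(t)+O(t^{1/\nu}\log t)\qquad\text{as }t\to\infty,
\end{equation}
and for fixed $o\in X$ and all $r\geqslant1$,
\begin{equation}\label{volume}
C^{-1}r^{\frac{2\nu}{\nu+1}}\leqslant\Vol B_\omega(o,r)\leqslant Cr^{\frac{2\nu}{\nu+1}}.
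\end{equation}
\end{theorem}

We obtain $\omega$ as a limit of K\"ahler metrics on $M$ with nonnegative Ricci curvature. The key point is that a K\"ahler potential on $X$ is close to a convex function of $t$ outside a set of exponentially small measure. Combined with the comparison principle, this carries an upper bound for the potential from the largest scale down to a fixed compact set. Completeness then follows from the Li-Yau Harnack inequality.

\begin{remark}
The pairs and classes of \cite{Chen} and \cite{Song} are all covered by Theorem \ref{main}; see Corollary \ref{calabi} and \cite[Section 3.1]{Song}. We know of no earlier general existence theorem for singular irreducible $D$, for $1<\nu<n$, or for nef and big $N_D$ when $n\geqslant4$. In these cases we describe the potential at infinity, but not the metric tensor. The theorem of Chen-Wei \cite{CW} does not assume (1), so it is not formally contained in ours.
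\end{remark}

The metric is determined by very coarse information on its potential.

\begin{theorem}\label{unique}
In Theorem \ref{main}, let $\tilde\omega=\beta+\ddb\tilde\phi$ be any K\"ahler metric on $X$ with $\tilde\omega^n=\mu$ and
\begin{equation}\label{tame}
\tilde\phi/t\to+\infty,\qquad\tilde\phi\leqslant Ct^{1+1/\nu}\qquad\text{as }t\to\infty.
\end{equation}
Then $\tilde\omega=\omega$.
\end{theorem}

It follows that, for fixed $S$, the metric $\omega$ depends only on $\kk=[\beta]|_X$. We denote it by $\omega_\kk$, where $\kk$ ranges over the image $\mathcal K\subset H^2(X,\RR)$ of the K\"ahler cone of $M$. For smooth $D$ we can replace \eqref{tame} by a one-sided bound on the metric. Fix a K\"ahler form $\beta_0$ on $M$ and put $\cyl=\beta_0+i\pp t\wedge\bp t$.

\begin{theorem}\label{liouville}
Let $(M,D)$ be admissible with $D$ smooth. There is $\epsilon=\epsilon(M,D)>0$ with the following property. If $\tilde\omega$ is a Ricci-flat K\"ahler metric on $X$, not assumed complete, such that $[\tilde\omega]\in\mathcal K$ and $\tilde\omega\leqslant Ce^{\epsilon\sqrt t}\cyl$ outside a compact set, then $\tilde\omega=c\,\omega_\kk$ for some $c>0$ and $\kk\in\mathcal K$.
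\end{theorem}

\begin{corollary}\label{calabi}
Let $M$ be a compact K\"ahler manifold of dimension $n\geqslant3$, and let $D\in|-K_M|$ be smooth with ample normal bundle. Scale $S$ so that the metrics of \cite{Chen} have volume form $\mu$. Then $(M,D)$ is admissible, $\mathcal K=H^2_+(X)$, and $\omega_\kk$ is Chen's metric in the class $\kk$. Let $\omega$ be one of these metrics and $z=t^{1/n}$. There is $\epsilon=\epsilon(M,D)>0$ such that the Ricci-flat K\"ahler metrics on $X$ satisfying
\[
\tilde\omega\leqslant Ce^{\epsilon z^{n/2}}\omega\qquad\text{outside a compact set, for some }C,
\]
are exactly the metrics $c\,\omega_\kk$ with $c>0$ and $\kk\in H^2_+(X)$. In particular, a Ricci-flat K\"ahler metric $\tilde\omega\in[\omega]$ with $|\tilde\omega-\omega|_\omega\to0$ at infinity equals $\omega$.
\end{corollary}

The last statement answers the question in \cite[Section 8.2]{Chen}. The distance $r$ is comparable to $z^{(n+1)/2}$, so the factor $e^{\epsilon z^{n/2}}$ exceeds every power of $r$. It is the rate in the Liouville theorem of Sun-Zhang \cite{SZ} for harmonic functions. Some growth condition is necessary, by Example \ref{counter}. The proofs of Theorems \ref{main}, \ref{unique} and \ref{liouville} do not use the results of \cite{Chen}.

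\subsection*{Outline of the paper}
In Section \ref{geometry} we attach a convex profile to each potential and prove that the potential concentrates near its profile. The idea of comparing plurisubharmonic functions with convex ones through a uniform Skoda inequality comes from Y.~Li's work on Calabi-Yau degenerations \cite{Li1,Li2}.

In Section \ref{estimates} we use the Monge-Amp\`ere equation to turn concentration into a pointwise lower bound. The comparison with an auxiliary equation made there follows Guo-Phong-Tong \cite{GPT}.

In Section \ref{existence} we bound the approximate solutions from above, pass to the limit, and prove completeness and \eqref{volume}. Section \ref{asymptotics} proves \eqref{asymp}.

Section \ref{uniqueness} contains the uniqueness results. The integrations by parts there are a localized form of those of B\l ocki \cite{Bl}. In Section \ref{discussion} we give examples and open questions.

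The positive constants $c,C,\alpha$ may change from line to line. Unless we say otherwise, they depend only on $(M,S,h,\beta)$ and the base point $o$. In Sections \ref{asymptotics} and \ref{uniqueness} they may also depend on the given solutions.

\subsection*{Related work on complete Calabi-Yau manifolds}
The perturbation method of \cite{TY} was developed by Hein \cite{Hein}, and Collins-Li \cite{CL} applied it when $D$ has two transverse components. Santoro \cite[Section 6]{San} considered approximately Ricci-flat models for smooth semiample $D$. Compact approximations have also been used before. Biquard-Guenancia \cite{BG} recover the Tian-Yau metric from conic K\"ahler-Einstein metrics. In the case of Euclidean volume growth, J.~Liu \cite{Liu} constructs metrics with a prescribed asymptotic cone by solving equations on a compactification, with the canonical volume form on larger and larger regions. Our approximation is of the same kind, but his estimates rest on comparison with the given cone. For uniqueness of asymptotically conical metrics, see Conlon-Hein \cite{CH} and Benabida \cite{Ben}.

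\section{Geometry near the divisor}\label{geometry}

From now on $(M,D)$ is admissible and $a=1+1/\nu$. A \emph{potential} is a function $\phi\in C^\infty(X)$ with $\omega_\phi:=\beta+\ddb\phi>0$. A function $v$ is \emph{$\eta$-psh} if $\eta+\ddb v\geqslant0$.

\subsection{The volume form}
We identify $X$ with its preimage in $M'$. Let $s=-\log|S'|^2$, where $S'$ is a defining section of $D'$. The divisor $\pi^*D-D'$ is effective, so after scaling the Hermitian metrics we have
\[
t\geqslant s\geqslant1.
\]
Adding a constant to $t$ affects none of our statements. If $D$ is smooth we take $M'=M$ and $s=t$. Note that $\mu$ is uniformly equivalent to $e^t\beta^n$.

Cover $D'$ by finitely many charts $(w,y_1,\dots,y_{n-1})$ in which $D'=\{w=0\}$ and the exceptional divisors are among the $\{y_j=0\}$. We call $(\log w,y)$ \emph{cylindrical coordinates}. By Definition \ref{setting}(2), $\pi^*\Omega=g(w,y)\,d\log w\wedge dy$ with $g$ holomorphic, so $\mu$ has bounded density in these coordinates. Also $s=-\log|w|^2+O(1)$ and $t-s=-\sum b_j\log|y_j|^2+O(1)$ with $b_j\geqslant0$.

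\begin{lemma}\label{mass}
For $T\geqslant0$ we have $\mu(\{t\leqslant T\})=\kappa T+O(1)$ and $\int_{\{t\geqslant T\}}\beta^n\leqslant Ce^{-T}$.
\end{lemma}

\begin{proof}
Polar coordinates in $w$ give $\mu(\{s\leqslant T\})=\kappa T+O(1)$. For small $\alpha$, the integral of $e^{\alpha(t-s)}\mu$ over $\{\sigma\leqslant s\leqslant\sigma+1\}$ is bounded independently of $\sigma$. Hence $\mu(\{s\leqslant T<t\})\leqslant C\sum_{j\geqslant0}e^{-\alpha j}$, which proves the first claim. In particular $\mu(\{T\leqslant t\leqslant T+1\})\leqslant C$, and the second claim follows from $\beta^n\leqslant Ce^{-t}\mu$.
\end{proof}

\subsection{A uniform Skoda inequality}

\begin{lemma}\label{skoda}
For each $B\geqslant1$ there are $\alpha,C>0$ with the following property. Let $\sigma\geqslant0$, and let $v$ be a continuous $\pi^*(\beta+\theta)$-psh function on $M'\setminus D'$. Suppose that $v\leqslant B+|s-\sigma|$ on $\{|s-\sigma|\leqslant C\}$, and that $v\geqslant-B$ at some point of $\{|s-\sigma|\leqslant B\}$. Then
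\[
\int_{\{|s-\sigma|\leqslant1\}}e^{-\alpha v}\,d\mu\leqslant C.
\]
\end{lemma}

\begin{proof}
Give $M'\setminus D'$ the metric $\beta'+i\pp s\wedge\bp s$, where $\beta'$ is a Hermitian form on $M'$. It is uniformly Euclidean in cylindrical coordinates, and $s$ is Lipschitz. So every point is the center of a holomorphic coordinate ball of fixed radius in which the metric is uniformly Euclidean, $\mu$ has bounded density, and $\pi^*(\beta+\theta)$ has a bounded potential. Since $D'$ is connected, any two points of $\{|s-\sigma|\leqslant B\}$ are joined by a path whose length is bounded in terms of $B$.

We use a standard consequence of the compactness theorem for psh functions and \cite[Theorem 4.4.5]{Ho}. If $u$ is psh on the unit ball, $u\leqslant A$ and $\sup_{B_{1/2}}u\geqslant-A$, then $\int_{B_{1/2}}e^{-\alpha u}\leqslant C$, with $\alpha$ and $C$ depending only on $A$ and $n$. In particular, the supremum of $u$ on any ball inside $B_{1/2}$ is bounded below in terms of $A$ and the radius.

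Apply this to $v$ plus the local potential, along a chain of coordinate balls which starts at the point where $v\geqslant-B$ and follows one of the paths above. The number of balls is bounded, and they lie in $\{|s-\sigma|\leqslant C\}$ if $C$ is large. We get a uniform bound for the integral of $e^{-\alpha v}$ on the half-size ball around any point of $\{|s-\sigma|\leqslant1\}$. A bounded number of such balls cover this set.
\end{proof}

The functions $s$ and $t$ differ by an unbounded amount near $\Sing D$. The next lemma lets us leave that region.

\begin{lemma}\label{move}
Let $v$ be a continuous $(\beta+\theta)$-psh function on $M$. For every $x\in X$ there is $x'\in X$ with $|s(x')-t(x)|\leqslant C$ and $v(x')\geqslant v(x)-C$.
\end{lemma}

\begin{proof}
The function $t-s$ is bounded outside any neighborhood of $\Sing D$, and there we take $x'=x$. By compactness it remains to treat points $x$ near a given $x_0\in\Sing D$. Take coordinates centered at $x_0$ and a local equation $f$ of $D$. Since $\dim\Sing D\leqslant n-2$, there is a complex $2$-plane through $0$ which meets $\Sing D$ at $0$ in an isolated point. Let $Q$ be a small ball around $0$ in this plane, with $\pp Q\cap\Sing D=\emptyset$. For $x$ near $0$, the sphere $x+\pp Q$ stays a fixed distance from $\Sing D$.

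The analytic set $(x+Q)\cap\{f=f(x)\}$ has no isolated points. Apply the maximum principle on it to the sum of $v$ and a bounded local potential of $\beta+\theta$. This gives $x'\in x+\pp Q$ with $f(x')=f(x)$ and $v(x')\geqslant v(x)-C$. Then $s(x')=t(x')+O(1)=t(x)+O(1)$.
\end{proof}

\subsection{The convex profile of a potential}
Let $f$ be a local equation of $D$. The \L ojasiewicz inequality \cite{Loj} states that $|df|\geqslant c|f|^{1-\delta}$ near each zero of $f$, for some $\delta>0$. Hence there is $\gamma>0$ such that $|\pp t|^2_\beta\geqslant e^{2\gamma t}$ for large $t$. In particular all large values of $t$ are regular. Put
\[
b=e^{-\gamma t},\qquad\tau=t-b,
\]
so that $0<b<1$. At each point with $t$ large, choose a $(1,0)$-vector $\xi$ with $\pp t(\xi)=1$ and $|\xi|_\beta^2\leqslant e^{-2\gamma t}$. Since $\ddb b=b(\gamma^2\,i\pp t\wedge\bp t-\gamma\theta)$, there is $T_0\geqslant2$ such that
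\begin{equation}\label{xi}
b_{\xi\bar\xi}>\beta_{\xi\bar\xi}+\theta_{\xi\bar\xi}\qquad\text{on }\{\tau\geqslant T_0\}.
\end{equation}
We also take $T_0$ so large that $\int_{\{t\leqslant T_0\}}\theta^\nu\wedge\beta^{n-\nu}>0$.

\begin{definition}
A potential $\phi$ is \emph{normalized} if $\max_{\{\tau\leqslant T_0\}}(\phi+b)=0$. Its \emph{profile} is then defined by $m(T)=\max_{\{\tau\leqslant T\}}(\phi+b)$ for $T\geqslant T_0$, and $m(T)=0$ for $T\leqslant T_0$.
\end{definition}

\begin{lemma}\label{profile}
The profile is convex and nondecreasing, and $\phi<m(t)$ on $X$. If $m(T)>0$, there is a point with $T\leqslant t\leqslant T+1$ and $\phi\geqslant m(T)-1$.
\end{lemma}

\begin{proof}
Clearly $m$ is nondecreasing and $\phi<m(\tau)\leqslant m(t)$. Let $T_0\leqslant T'<T''$, and let $L$ be the affine function which agrees with $m$ at $T'$ and $T''$. Its slope is nonnegative, so $(\phi+b-L(\tau))_{\xi\bar\xi}>0$ by \eqref{xi}. By the maximum principle, $\phi+b\leqslant L(\tau)$ on $\{T'\leqslant\tau\leqslant T''\}$. Hence $m\leqslant L$ on $[T',T'']$, and $m$ is convex. If $m(T)>0$, convexity gives $m(T')<m(T)$ for all $T'<T$. The maximum defining $m(T)$ is therefore attained on $\{\tau=T\}$.
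\end{proof}

We write $m'$ for the right derivative. For $T>0$ the quotient $m(T)/T$ is nondecreasing, and
\begin{equation}\label{slopes}
m(T)/T\leqslant m'(T)\leqslant m(2T)/T.
\end{equation}

\begin{proposition}\label{concentration}
For each $T_1>T_0$ there are $\alpha,C>0$ with the following property. Let $\phi$ be a normalized potential with $m(T_1)>0$. If $T\geqslant T_1$, $\lambda\geqslant0$ and $q\geqslant\max\{1,m'(T+\lambda+2)\}$, then
\[
\mu\big(\{t\leqslant T,\ \phi<m(t)-q\lambda\}\big)\leqslant CTe^{-\alpha\lambda}.
\]
\end{proposition}

\begin{proof}
Put $T'=T+\lambda+2$ and $L(x)=m(T')+2q(x-T')$. Then
\begin{equation}\label{Lm}
L(x)\leqslant m(x)-q(T'-x)\qquad\text{for }x\leqslant T'.
\end{equation}
Define $\hat\phi=\max\{\phi,L(t)\}$ on $\{t\leqslant T'\}$ and $\hat\phi=L(t)$ elsewhere. This function is $\beta$-psh, because $\theta\geqslant0$ and $\phi<L(t)$ on $\{t=T'\}$. The function $v=\hat\phi/(2q)-t$ is constant near $D$, so it is a continuous $(\beta+\theta)$-psh function on $M$.

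Let $g(x)=m(x)/(2q)-x$ for $x\leqslant T'$, and $g(x)=g(T')$ for $x\geqslant T'$. Then $g$ is nonincreasing and $1$-Lipschitz, and $v\leqslant g(t)\leqslant g(s)$ on $X$. By continuity, $\pi^*v-g(\sigma)\leqslant|s-\sigma|$ on $M'\setminus D'$ for every $\sigma$.

Let $0\leqslant\sigma\leqslant T$. Lemma \ref{profile}, at the level $\max\{\sigma,T_1\}$, gives a point with $|t-\sigma|\leqslant T_1+1$ and $v\geqslant g(\sigma)-T_1-2$. After moving this point by Lemma \ref{move}, we may apply Lemma \ref{skoda} to $\pi^*v-g(\sigma)$, with $B$ depending only on $T_1$. Thus
\[
\mu\big(\{\sigma\leqslant s\leqslant\sigma+1,\ v<g(\sigma)-\lambda/2\}\big)\leqslant Ce^{-\alpha\lambda}.
\]
Now suppose that $t\leqslant T$ and $\phi<m(t)-q\lambda$ at some point. By \eqref{Lm} also $\hat\phi<m(t)-q\lambda$ there. So $v<g(t)-\lambda/2\leqslant g(\sigma)-\lambda/2$, where $\sigma=\lfloor s\rfloor$. Summing over the integers $\sigma\in[0,T]$ finishes the proof.
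\end{proof}

\section{Lower Bounds for the Potential}\label{estimates}

\subsection{Two barrier arguments}

\begin{lemma}\label{profilelower}
There are $c_1\in(0,1]$ and $T_1\geqslant T_0+1$ with the following property. If $T\geqslant T_1$ and $\phi$ is a normalized potential with $\omega_\phi^n=\mu$ on $\{t\leqslant T\}$, then $m(T)\geqslant c_1T^a$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} We estimate the volume form of a function of $t$. The form $\eta=\theta+\ddb\log(1+|S|_h^2)$ is smooth on $M$. On $X$ it equals $\ddb\log(1+e^t)$, which is a combination of $\theta$ and $i\pp t\wedge\bp t$ with positive coefficients. Since $\eta\geqslant0$ and $[\eta]^{\nu+1}=0$, we have $\eta^{\nu+1}=0$ pointwise. Hence $\theta^{\nu+1}=0$ and $i\pp t\wedge\bp t\wedge\theta^\nu=0$. Moreover $i\pp t\wedge\bp t\leqslant Ce^t\beta$, as $|\pp t|=|\nabla S|/|S|$. For $A>0$ and $G$ smooth, convex and nondecreasing, it follows that
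\begin{equation}\label{radial}
(A\beta+\ddb G(t))^n\leqslant C_A\big((1+G')^\nu e^{-t}+G''(1+G')^{\nu-1}\big)\mu.
\end{equation}

\textbf{Step 2:} We build a supersolution. Let $K=\int_M\beta^n/\int_M\theta\wedge\beta^{n-1}$. Solving a Poisson equation gives $U\in C^\infty(M)$ such that $\beta-K\theta+\ddb U$ is trace-free with respect to $\beta$. Choose $A$ so that this form is at most $A\beta$. Let $G$ vanish on $(-\infty,T']$ and satisfy $0\leqslant G''(x)\leqslant\delta x^{1/\nu-1}$ for $x\geqslant T'$, with equality on the right for $x\geqslant T'+1$. Fix $T'$ large and $\delta>0$ small, so that the right side of \eqref{radial} is less than $\mu$ on $\{t\geqslant T'\}$.

Put $\Psi=U-Kt+G(t)$. At a local maximum of $\phi-\Psi$ in $\{t<T\}$ we would have $0<\omega_\phi\leqslant\beta+\ddb\Psi$. This is impossible if $t\leqslant T'$, where the right side is trace-free. It is impossible if $t\geqslant T'$, by \eqref{radial}. So the maximum of $\phi-\Psi$ on $\{t\leqslant T\}$ is attained on $\{t=T\}$. By normalization, $\phi\geqslant-1$ at some point with $t\leqslant T_0+1$. Therefore $m(T)\geqslant G(T)-KT-C$, and $G(T)\geqslant cT^a$ for large $T$.
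\end{proof}

We fix this $T_1$ in Proposition \ref{concentration}. The next lemma uses Ko\l odziej's estimate \cite{Ko} (see also \cite{GPT}): if a K\"ahler form $\beta+\ddb U$ on $M$ has volume form $f\beta^n$, then the oscillation of $U$ is bounded in terms of $(M,\beta)$ and an upper bound for $\int_Mf\log^{n+1}(1+f)\,\beta^n$.

\begin{lemma}\label{auxiliary}
Let $\phi$ be a potential with $\omega_\phi^n\leqslant\mu$, and let $q\geqslant0$ and $k\in\RR$. Suppose that $\phi-qt\to+\infty$ as $t\to\infty$, and that
\[
\int_{\{\phi<qt-k\}}t^{n+1}\,d\mu\leqslant\frac12\int_M\beta^n.
\]
Then $\phi\geqslant qt-k-C$ on $X$.
\end{lemma}

\begin{proof}
Take a smooth $\chi:X\to[0,1]$ which equals $1$ on $\{\phi\leqslant qt-k-1\}$ and $0$ on $\{\phi\geqslant qt-k\}$. It has compact support. There is $\delta\in[\frac12,1]$ such that $f\beta^n:=\chi\mu+\delta\beta^n$ has the same total mass as $\beta^n$. Since $f\leqslant Ce^t$,
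\[
\int_Mf\log^{n+1}(1+f)\,\beta^n\leqslant C\int_X\chi t^{n+1}d\mu+C\int_Mt^{n+1}\beta^n\leqslant C.
\]
By the theorems of Yau and Ko\l odziej there is a K\"ahler form $\beta+\ddb U$ with volume form $f\beta^n$ and $|U|\leqslant C$. The function $\phi-qt-U$ attains its minimum at some $x\in X$. At this point $\omega_\phi\geqslant\beta+\ddb U$, so $\mu\geqslant f\beta^n>\chi\mu$. Thus $\chi(x)<1$, and $(\phi-qt)(x)>-k-1$. The lemma follows from the bound on $U$.
\end{proof}

\subsection{From the profile to the potential}
In this subsection $R\in[T_1,\infty]$, and $\phi$ is a normalized potential with
\begin{equation}\label{subeq}
\omega_\phi^n\leqslant\mu\ \text{ on }X,\qquad\omega_\phi^n=\mu\ \text{ on }\{t\leqslant R\}.
\end{equation}
No constant depends on $R$. Put $\rho(T)=\min\{T,R\}^{1/\nu}$. Lemma \ref{profilelower} and the monotonicity of $m(T)/T$ give
\begin{equation}\label{mlower}
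m(T)\geqslant c_1T\rho(T)\qquad\text{for }T\geqslant T_1.
\end{equation}

\begin{lemma}\label{shell}
Let $\Lambda\geqslant1$ and $T\geqslant T_1$, and suppose that $m(x)\leqslant\Lambda x\rho(x)$ for $x\geqslant T$. Then $m'(4T)\leqslant16\Lambda\rho(T)$ and
\[
\mu\big(\{T\leqslant t\leqslant2T,\ \phi<m(t)/2\}\big)\leqslant CTe^{-cT/\Lambda},
\]
where $c$ and $C$ do not depend on $\Lambda$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{slopes} and $\rho(8T)\leqslant8\rho(T)$. Put $q=16\Lambda\rho(T)$ and $\lambda=c_1T/(32\Lambda)$. Then $2T+\lambda+2\leqslant4T$, and $q\lambda\leqslant m(t)/2$ on $\{t\geqslant T\}$ by \eqref{mlower}. Now apply Proposition \ref{concentration} at the level $2T$.
\end{proof}

Let $m^*(q)=\sup_{x\geqslant0}(qx-m(x))$ be the Legendre transform of the profile.

\begin{proposition}\label{lower}
Suppose that $m(x)\leqslant\Lambda x\rho(x)$ for all $x\geqslant1$, where $\Lambda\geqslant1$. There are $q_0\geqslant2$ and $C$, depending also on $\Lambda$, with the following property. If $q_0\leqslant q\leqslant\frac12c_1R^{1/\nu}$ and $\phi-qt\to+\infty$ as $t\to\infty$, then
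\[
\phi\geqslant qt-m^*(q)-Cq\log q\quad\text{on }X,\qquad\text{and}\qquad m^*(q)\leqslant Cq^{\nu+1}.
\]
\end{proposition}

\begin{proof}
Put $T=(2q/c_1)^\nu$. Then $T_1\leqslant T\leqslant R$ if $q_0$ is large. By \eqref{mlower} we have $qx\leqslant m(x)/2$ for $x\geqslant T$, so $0\leqslant m^*(q)\leqslant qT$. For a constant $A>0$ to be chosen, let
\[
W=\{\phi<qt-m^*(q)-Aq\log q\}.
\]
On $W\cap\{t\geqslant T\}$ we have $\phi<m(t)/2$. By Lemma \ref{shell},
\[
\int_{W\cap\{t\geqslant T\}}t^{n+1}d\mu\leqslant C\sum_{j\geqslant0}(2^jT)^{n+2}e^{-c2^jT/\Lambda},
\]
which tends to $0$ as $q\to\infty$. On all of $W$ we have $\phi<m(t)-q'\lambda$, where
\[
q'=16\Lambda\rho(T)=32\Lambda q/c_1\geqslant m'(4T),\qquad\lambda=\frac{Ac_1}{32\Lambda}\log q.
\]
Choose $A$ so that $\alpha\lambda=(\nu(n+2)+1)\log q$, with $\alpha$ from Proposition \ref{concentration}. For large $q$ we have $T+\lambda+2\leqslant4T$, and that proposition gives
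\[
\int_{W\cap\{t\leqslant T\}}t^{n+1}d\mu\leqslant CT^{n+2}e^{-\alpha\lambda}\leqslant C/q.
\]
So Lemma \ref{auxiliary} applies once $q_0$ is large.
\end{proof}

\section{Existence and Completeness}\label{existence}

\subsection{Approximate solutions}
Fix a smooth convex function $F$ with $F(x)=0$ for $x\leqslant0$ and $F(x)=x-1$ for $x\geqslant2$. For large finite $R$, the form $\mu_R=e^{-F(t-R)}\mu$ extends to a smooth positive volume form on $M$. Its mass is $\kappa R+O(1)$ by Lemma \ref{mass}. Define $p_R>0$ by $P(p_R)=\int_M\mu_R$. Then
\[
C_1^{-1}R^{1/\nu}\leqslant p_R\leqslant C_1R^{1/\nu}
\]
for some $C_1\geqslant1$. By Yau's theorem the class $[\beta+p_R\theta]$ contains a K\"ahler form $\omega_R$ on $M$ with $\omega_R^n=\mu_R$. On $X$ we write $\omega_R=\beta+\ddb\phi_R$, where $\phi_R$ is normalized and $\phi_R-p_Rt$ extends smoothly to $M$. Then $\phi_R$ satisfies \eqref{subeq}, and
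\[
\operatorname{Ric}(\omega_R)=\ddb F(t-R)\geqslant0.
\]

\begin{proposition}\label{upper}
The profile $m$ of $\phi_R$ satisfies $m(T)\leqslant CT\rho(T)$ for all $T\geqslant1$, with $C$ independent of $R$.
\end{proposition}

\begin{proof}
Since $\phi_R-p_Rt$ is bounded and $m$ is convex, we have $m(T)\leqslant p_RT$. So $m(T)\leqslant C_1T\rho(T)$ for $T\geqslant R$. Let $\Lambda>C_1$ be a constant to be chosen. Suppose that $m(T)\geqslant\Lambda T\rho(T)$ for some $T\geqslant T_1$, and let $T_*<R$ be the largest such $T$. Put
\[
q=\frac{m(T_*)}{2T_*}=\frac12\Lambda T_*^{1/\nu}\leqslant\frac{p_R}2,\qquad W=\{\phi_R<qt\}.
\]
We estimate $\mu(W)$ from both sides.

On $\{t\geqslant T_*\}$ we have $qt\leqslant m(t)/2$. By the maximality of $T_*$, Lemma \ref{shell} applies at every level $2^jT_*$ with $j\geqslant0$. Together with Lemma \ref{mass} this gives
\[
\mu(W)\leqslant CT_*+C\sum_{j\geqslant0}2^jT_*e^{-c2^jT_*/\Lambda}\leqslant C_2(T_*+\Lambda).
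\]

For the other side we use the comparison principle \cite{GZ}: if $\eta$ is a K\"ahler form on $M$ and $u,v$ are bounded $\eta$-psh functions, then $\int_{\{u<v\}}(\eta+\ddb v)^n\leqslant\int_{\{u<v\}}(\eta+\ddb u)^n$. Take $\eta=\beta+p_R\theta$, $u=\phi_R-p_Rt$ and $v=\max\{(q-p_R)t,\min_Mu-1\}$. Then $\{u<v\}=W$, and $v=(q-p_R)t$ on this open set. By normalization $W$ contains $\{t\leqslant T_0\}$. Hence
\[
\mu(W)\geqslant\int_W\omega_R^n\geqslant\int_{\{t\leqslant T_0\}}(\beta+q\theta)^n\geqslant c_2\Lambda^\nu T_*.
\]

The constants $c_2$ and $C_2$ do not depend on $\Lambda$ or $R$. Fix $\Lambda$ with $c_2\Lambda^\nu\geqslant C_2+1$. Then $T_*\leqslant C_2\Lambda$. So in all cases $m(T)\leqslant\Lambda T\rho(T)$ for $T\geqslant\max\{T_1,C_2\Lambda\}$. Smaller $T$ are covered by the monotonicity of $m(T)/T$.
\end{proof}

Propositions \ref{lower} and \ref{upper} give constants $q_0,c,C_3$, independent of $R$, such that $cR^{1/\nu}<p_R$ and
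\begin{equation}\label{twosided}
qt-C_3q^{\nu+1}\leqslant\phi_R\leqslant C_3t^a\qquad\text{whenever }q_0\leqslant q\leqslant cR^{1/\nu}.
\end{equation}
In particular $\phi_R\geqslant1-C_4$ for a uniform constant $C_4>0$.

\subsection{Passing to the limit}

\begin{proposition}\label{limit}
There is a potential $\phi$ with $\omega_\phi^n=\mu$ and $ct^a-C\leqslant\phi\leqslant Ct^a$, such that $\omega=\omega_\phi$ is complete and satisfies \eqref{volume}.
\end{proposition}

\begin{proof}
\textbf{Step 1:} We extract a limit. Write $\Delta=\tr_{\omega_R}\ddb$. Since $\operatorname{Ric}(\omega_R)\geqslant0$, the Chern-Lu inequality \cite{Lu} gives $\Delta\log\tr_{\omega_R}\beta\geqslant-A\tr_{\omega_R}\beta$, where $A\geqslant0$ depends only on the curvature of $\beta$. On $X$ we have $\Delta\phi_R=n-\tr_{\omega_R}\beta$. So the function $Q=\log\tr_{\omega_R}\beta-(A+1)\phi_R$ satisfies
\[
\Delta Q\geqslant\tr_{\omega_R}\beta-n(A+1).
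\]
It tends to $-\infty$ along $D$. At its maximum $\tr_{\omega_R}\beta\leqslant n(A+1)$, and hence $Q\leqslant C$ on $X$. Together with \eqref{twosided} and $\omega_R^n\leqslant\mu$, this shows that $\omega_R$ is uniformly equivalent to $\beta$ on each compact subset of $X$. The complex Evans-Krylov estimate \cite{Wang} and Schauder theory then give local bounds for all derivatives of $\phi_R$.

Along a sequence $R\to\infty$, the $\phi_R$ therefore converge in $C^\infty_{\mathrm{loc}}(X)$ to a potential $\phi$ with $\omega_\phi^n=\mu$. It satisfies \eqref{twosided} for all $q\geqslant q_0$. Taking for $q$ a small multiple of $t^{1/\nu}$, we get $\phi\geqslant ct^a-C$.

\textbf{Step 2:} We prove completeness. Fix $q\geqslant q_0$ and take $R$ large. The function
\[
u=qt-\frac q{p_R}\phi_R-C_3q^{\nu+1}
\]
is smooth on $M$ and satisfies $\Delta u\geqslant-n$. By \eqref{twosided}, $u\leqslant\phi_R+C_4$. Let $\zeta$ be a smooth concave nondecreasing function with $\zeta(x)=x$ for $x\leqslant\max\{1,\max_Mu\}$, and constant for large $x$. Then $f=\zeta(\phi_R+C_4)$ is smooth and positive on $M$, and
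\[
u\leqslant f,\qquad\Delta f\leqslant n,\qquad f(o)\leqslant C.
\]
Let $x\in X$ and $\ell=1+\operatorname{dist}_{\omega_R}(o,x)^2$. On the compact manifold $(M,\omega_R)$ of nonnegative Ricci curvature, the Li-Yau Harnack inequality \cite{LY} gives $(e^{\ell\Delta}f)(x)\leqslant C(n)(e^{2\ell\Delta}f)(o)$. Therefore
\[
u(x)\leqslant(e^{\ell\Delta}u)(x)+n\ell\leqslant C(n)(e^{2\ell\Delta}f)(o)+n\ell\leqslant C(n)\big(f(o)+2n\ell\big)+n\ell\leqslant C\ell.
\]
Let $r(x)=\operatorname{dist}_\omega(o,x)$. Local smooth convergence gives $\limsup_R\operatorname{dist}_{\omega_R}(o,x)\leqslant r(x)$, and $p_R\to\infty$. Hence $qt-C_3q^{\nu+1}\leqslant C(1+r^2)$ on $X$ for every $q\geqslant q_0$. Choosing $q$ as in Step 1, we find
\begin{equation}\label{distance}
t^a\leqslant C(1+r^2).
\end{equation}
As $t$ is proper, $\omega$ is complete. Since $2/a=2\nu/(\nu+1)$, the upper bound in \eqref{volume} follows from \eqref{distance} and Lemma \ref{mass}.

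\textbf{Step 3:} We prove the lower bound in \eqref{volume}. Near a smooth point of $D$, take coordinates $(w,y)$ on a neighborhood of the closed unit polydisc, with $D=\{w=0\}$. Write $w=e^{-x+i\vartheta}$ with $x\geqslant0$. Then $t=2x+O(1)$ and $\mu\geqslant c\,dx\,d\vartheta\,dy$, where $dy$ is Lebesgue measure. Let $v$ be the sum of $\phi$ and a smooth local potential of $\beta$. The function $\bar v(x)=\int v\,d\vartheta\,dy$ is convex and $O(x^a)$, so $\bar v'(T)\leqslant CT^{1/\nu}$ for $T\geqslant1$. As $|\pp_x|^2_\omega$ is a constant multiple of $v_{xx}+v_{\vartheta\vartheta}$,
\[
\int\!\!\int_0^T|\pp_x|_\omega^2\,dx\,d\vartheta\,dy\leqslant C\big(\bar v'(T)-\bar v'(0)\big)\leqslant CT^{1/\nu}.
\]
By the Chebyshev and Cauchy-Schwarz inequalities, the segment $0\leqslant x\leqslant T$ has length at most $CT^{a/2}$ for at least half of the parameters $(\vartheta,y)$. These segments start in a fixed compact set. Hence $\Vol B_\omega(o,CT^{a/2})\geqslant cT$.
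\end{proof}

\section{Asymptotics of the Potential}\label{asymptotics}

We call a potential $\phi$ a \emph{tame solution} if $\omega_\phi^n=\mu$ and $\phi$ satisfies \eqref{tame}. The potential of Proposition \ref{limit} is tame, so Proposition \ref{sharp} below completes the proof of Theorem \ref{main}.

\begin{lemma}\label{mixed}
Let $\phi_1,\dots,\phi_k$ be potentials with $|\phi_j|\leqslant Ct^a$, where $k\leqslant n$. Then for $T\geqslant1$,
\[
\int_{\{t\leqslant T\}}\omega_{\phi_1}\wedge\dots\wedge\omega_{\phi_k}\wedge\theta^{n-k}\leqslant CT^{1-\frac{n-k}\nu}.
\]
\end{lemma}

\begin{proof}
Choose $q=CT^{1/\nu}\geqslant1$ with $|\phi_j|\leqslant qT$ on $\{t\leqslant2T\}$. On this set take a regularized maximum of $\phi_j$ and $4q(t-\frac32T)$, and extend it by $4q(t-\frac32T)$ outside. We obtain a K\"ahler form on $M$ in the class $[\beta+4q\theta]$ which equals $\omega_{\phi_j}$ on $\{t\leqslant T\}$. So the integral is at most $\int_M(\beta+4q\theta)^k\wedge\theta^{n-k}\leqslant(4q)^{k-n}P(4q)$.
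\end{proof}

\begin{proposition}\label{sharp}
Every tame solution satisfies \eqref{asymp}.
\end{proposition}

\begin{proof}
\textbf{Step 1:} We compare $\phi$ with its profile. We may assume that $\phi$ is normalized. By \eqref{tame} and Lemma \ref{profilelower}, $m(T)$ is comparable to $T^a$ for large $T$. By \eqref{slopes}, $m'(T)$ is comparable to $T^{1/\nu}$. Apply Proposition \ref{lower} with $R=\infty$ and $q=m'(T)$, for which $qT-m^*(q)=m(T)$. This gives $\phi\geqslant m(T)-CT^{1/\nu}\log T$ on $\{t=T\}$. Let $\bar m$ be a mollification of $m$ at unit scale. It is smooth, convex and nondecreasing, and
\begin{equation}\label{close}
\phi=\bar m(t)+O(t^{1/\nu}\log t).
\end{equation}

\textbf{Step 2:} We show that $e(x)=P(\bar m'(x))-\kappa x$ satisfies
\begin{equation}\label{average}
I(T):=\int_0^Te(x)\,dx=O(T\log T).
\end{equation}
Let $\bar\omega=\beta+\ddb\bar m(t)$. The differential of $\bar m(t)-\bar m'(x)t$ vanishes along $\{t=x\}$. So for large $x$, Stokes' theorem and Lemma \ref{mass} give
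\[
\int_{\{t\leqslant x\}}\bar\omega^n=\int_{\{t\leqslant x\}}(\beta+\bar m'(x)\theta)^n=P(\bar m'(x))+O(1).
\]
Thus $\int_{\{t\leqslant x\}}(\bar\omega^n-\mu)=e(x)+O(1)$, and $I(T)=\int_X(T-t)_+(\bar\omega^n-\mu)+O(T)$.

Let $\chi=F(T+1-t)$, with $F$ as in Section \ref{existence}. It is supported in $\{t\leqslant T+1\}$ and differs from $(T-t)_+$ by at most $1$. With $\Gamma=\sum_{j=0}^{n-1}\bar\omega^j\wedge\omega_\phi^{n-1-j}$, integration by parts gives
\[
I(T)=\int_X(\bar m(t)-\phi)\,\ddb\chi\wedge\Gamma+O(T).
\]
Here $\ddb\chi=F''\,i\pp t\wedge\bp t-F'\theta$ is a difference of two semipositive forms. By Stokes' theorem they have the same integral against $\Gamma$. This integral is at most $\int_{\{t\leqslant T+1\}}\theta\wedge\Gamma\leqslant CT^{1-1/\nu}$, by Lemma \ref{mixed}. Now \eqref{average} follows from \eqref{close}.

\textbf{Step 3:} We solve for $\bar m$. The function $e(x)+\kappa x$ is nonnegative, nondecreasing and $O(x)$. So there is an interval in $[T/2,CT]$ of length $|e(T)|/(2\kappa)$, with $T$ as an endpoint, on which $e$ has constant sign and $|e|\geqslant|e(T)|/2$. Then \eqref{average} gives $e(T)^2\leqslant CT\log T$.

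Let $p=\psi'$. By \eqref{psi}, $p'(x)$ is comparable to $x^{1/\nu-1}$ and $p''(x)=O(x^{1/\nu-2})$. For large $x$, Taylor's formula gives
\[
\bar m'(x)=p\big(x+e(x)/\kappa\big)=p(x)+\kappa^{-1}p'(x)e(x)+O(x^{1/\nu-1}\log x).
\]
Integrate this from a fixed large number to $T$. By \eqref{average}, $\int p'e=[p'I]-\int p''I=O(T^{1/\nu}\log T)$. Hence $\bar m(T)=\psi(T)+O(T^{1/\nu}\log T)$, and \eqref{close} finishes the proof.
\end{proof}

\section{Uniqueness}\label{uniqueness}

\subsection{Tame solutions}

\begin{proof}[Proof of Theorem \ref{unique}]
Let $\phi_1,\phi_2$ be tame solutions, with metrics $\omega_1,\omega_2$. Put
\[
u=\phi_2-\phi_1,\quad v=\psi(t)-\phi_1,\quad\omega_0=\beta+\ddb\psi(t),\quad\hat\omega=\omega_0+\omega_1+\omega_2,\quad\Theta=\sum_{j=0}^{n-2}\omega_1^j\wedge\omega_2^{n-2-j},
\]
and write $\langle f\rangle=i\pp f\wedge\bp f$. By the arithmetic-geometric mean inequality,
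\begin{equation}\label{amgm}
-(\ddb u)^2\wedge\Theta=\omega_1\wedge\omega_2^{n-1}+\omega_2\wedge\omega_1^{n-1}-2\mu\geqslant0,
\end{equation}
with equality only at points where $\omega_1=\omega_2$. We will show that this form has integral zero.

Let $T$ be large, $H=T^a$ and $X_j=\{t\leqslant jT\}$. By Proposition \ref{sharp},
\[
|u|+|v|\leqslant E:=CT^{1/\nu}\log T\leqslant H\qquad\text{on }X_5.
\]
By Lemma \ref{mixed}, any product of $n$ forms taken from $\omega_0,\omega_1,\omega_2$ has integral at most $CT$ on $X_5$. Fix a smooth $\chi:\RR\to[0,1]$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and put $\chi_j=\chi(t/T-j)$ for $1\leqslant j\leqslant4$. On $X_5\setminus X_1$ we have $\omega_0\geqslant cH(T^{-1}\theta+T^{-2}\langle t\rangle)$, so
\begin{equation}\label{cutoff}
\pm\ddb\chi_j\leqslant CH^{-1}\omega_0,\qquad\langle\chi_j\rangle\leqslant CH^{-1}\omega_0.
\end{equation}

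\textbf{Step 1:} We prove rough gradient estimates. Let $f$ be $u$ or $v$. Since $\pm\ddb f\leqslant\hat\omega$, the closed form $\gamma_f=\frac12\ddb(f^2)+E\hat\omega$ satisfies $\gamma_f\geqslant\langle f\rangle$ on $X_5$. Let $\Gamma$ be a sum of products of $n-1$ closed $(1,1)$-forms which are semipositive on $X_5$. Integrating by parts and using \eqref{cutoff}, we get
\[
\int_{X_j}\gamma_f\wedge\Gamma\leqslant\frac12\int_Xf^2\,\ddb\chi_j\wedge\Gamma+E\int_X\chi_j\,\hat\omega\wedge\Gamma\leqslant CE\int_{X_{j+1}}\hat\omega\wedge\Gamma.
\]
Applying this once and twice, respectively, gives
\begin{equation}\label{rough}
\int_{X_3}\big(\langle u\rangle+\langle v\rangle\big)\wedge\hat\omega\wedge\Theta\leqslant CET,\qquad\int_{X_3}\langle u\rangle\wedge\langle v\rangle\wedge\Theta\leqslant CE^2T.
\end{equation}

\textbf{Step 2:} We use the equation. The form $\Gamma=\sum_{j=0}^{n-1}\omega_1^j\wedge\omega_2^{n-1-j}$ satisfies $\ddb u\wedge\Gamma=0$ and $2\Gamma\geqslant(\omega_1+\omega_2)\wedge\Theta$. Therefore
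\begin{equation}\label{fine}
\int_{X_3}\langle u\rangle\wedge(\omega_1+\omega_2)\wedge\Theta\leqslant2\int_X\chi_3\langle u\rangle\wedge\Gamma=\int_Xu^2\,\ddb\chi_3\wedge\Gamma\leqslant CE^2T/H.
\end{equation}

\textbf{Step 3:} We replace $\omega_1$ by $\omega_0=\omega_1+\ddb v$. Stokes' theorem gives
\[
\int_X\chi_2\langle u\rangle\wedge\ddb v\wedge\Theta=\int_X\chi_2\,i\pp u\wedge\bp v\wedge(\omega_2-\omega_1)\wedge\Theta-\int_Xi\pp\chi_2\wedge\bp v\wedge\langle u\rangle\wedge\Theta.
\]
Apply the Cauchy-Schwarz inequality with respect to the positive forms $\omega_1\wedge\Theta$, $\omega_2\wedge\Theta$ and $\langle u\rangle\wedge\Theta$. By \eqref{rough} and \eqref{fine}, the first term has modulus at most $C(E^2T/H)^{1/2}(ET)^{1/2}$. By \eqref{cutoff} and \eqref{rough}, the second has modulus at most $C(ET/H)^{1/2}(E^2T)^{1/2}$. Using \eqref{fine} again and $E\leqslant H$, we obtain
\[
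\int_{X_2}\langle u\rangle\wedge\omega_0\wedge\Theta\leqslant CE^{3/2}H^{-1/2}T.
\]
Finally $-(\ddb u)^2=\ddb\langle u\rangle$, so by \eqref{cutoff},
\[
-\int_X\chi_1(\ddb u)^2\wedge\Theta=\int_X\langle u\rangle\wedge\ddb\chi_1\wedge\Theta\leqslant CT(E/H)^{3/2}\leqslant CT^{-1/2}(\log T)^{3/2}.
\]
Letting $T\to\infty$ shows that the form \eqref{amgm} vanishes identically. Hence $\omega_1=\omega_2$.
\end{proof}

\begin{remark}\label{class}
Since $D$ is irreducible, the kernel of $H^2(M,\RR)\to H^2(X,\RR)$ is spanned by $[\theta]$. So a closed real $(1,1)$-form on $M$ which is exact on $X$ equals $\ddb(kt+f)$ on $X$, with $k\in\RR$ and $f\in C^\infty(M)$. Adding $kt+f$ to a function preserves \eqref{tame}. This shows that $\omega_\kk$ is well defined.
\end{remark}

\subsection{Metrics of moderate growth}
In this subsection $D$ is smooth. Then $\cyl$ is uniformly Euclidean in cylindrical coordinates, and $\cyl^n$ is uniformly equivalent to $\mu$. We first need an $\ddb$-lemma which nearly preserves the growth rate.

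\begin{lemma}\label{ddbar}
Let $0<\epsilon\leqslant1$, and let $\eta$ be a smooth exact real $(1,1)$-form on $X$ with $|\eta|_{\cyl}\leqslant Ce^{\epsilon\sqrt t}$. Then $\eta=\ddb\phi$, where $|\phi|+|d\phi|_{\cyl}\leqslant Ce^{2\epsilon\sqrt t}$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} We solve the equation near a point of $D$. Take coordinates $(w,y)$ on a neighborhood of $\{|w|\leqslant e^2,|y|\leqslant4\}$, with $D=\{w=0\}$. For integers $j\geqslant0$ put
\[
\sigma=-\log|w|^2,\qquad U_j^r=\{|\sigma-j|<r,\ |y|<r\},\qquad A_j=e^{\epsilon\sqrt j}.
\]
Rescaling $w$ identifies the pseudoconvex domains $U_j^4$ with each other, and each is the product of a circle and a convex set. The homotopy formula gives a real $1$-form $\gamma_j$ on $U_j^4$ with $d\gamma_j=\eta$ and $|\gamma_j|\leqslant CA_j$. Solve $\bp g_j=\gamma_j^{0,1}$ with H\"ormander's $L^2$ estimate \cite{Ho}, and put $\phi_j=2\operatorname{Im}g_j$. Then $\ddb\phi_j=\eta$, and interior estimates for the Laplacian give $|\phi_j|\leqslant CA_j$ on $U_j^3$.

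On $U_j^3\cap U_{j+1}^3$ the difference $\phi_{j+1}-\phi_j$ is pluriharmonic, so it equals $\Real f_j+k_j(\sigma-j)$ with $f_j$ holomorphic and $k_j\in\RR$. By gradient estimates we can arrange that $|f_j|+|k_j|\leqslant CA_j$ on $\{-\frac32\leqslant\sigma-j\leqslant\frac52,\ |y|\leqslant2\}$. Split the Laurent series in $w$ as $f_j=f_j^++f_j^-$, where $f_j^-$ contains the negative powers. For $|y|\leqslant2$, Cauchy's estimates give
\[
|f_j^+|\leqslant CA_j\ \text{ if }\sigma\geqslant j-1,\qquad|f_j^-|\leqslant CA_je^{(\sigma-j)/2}\ \text{ if }\sigma\leqslant j+2.
\]
On $U_l^1$ define
\[
\Phi=\phi_l-\sum_{j<l}\big(\Real f_j^++k_j(\sigma-j)\big)+\sum_{j\geqslant l}\Real f_j^-.
\]
The series converges because $A_j\leqslant A_le^{\sqrt{j-l}}$, and the definitions agree on overlaps. We have $\ddb\Phi=\eta$ and $|\Phi|\leqslant C(1+l)^2A_l\leqslant Ce^{2\epsilon\sqrt t}$.

\textbf{Step 2:} We glue the local solutions. Write $\eta=d\gamma$ on $X$, and let $d^c=\frac i2(\bp-\pp)$. After adding a multiple of $\sigma$ to $\Phi$, the closed form $d^c\Phi-\gamma$ has period zero on small loops around $D$. Near a point of $D$, the difference of two such local solutions is then the real part of a holomorphic function on a punctured polydisc. This difference is $O(|w|^{-1/2})$, so the negative Laurent coefficients vanish and it extends smoothly across $D$.

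Cover $M$ by finitely many of these charts and by balls in $X$ on which $\eta$ has a potential. Glue the local solutions with a partition of unity to get a function $\phi_0$. Then $\eta-\ddb\phi_0$ extends to a smooth closed form on $M$ which is exact on $X$. By Remark \ref{class} it equals $\ddb(kt+f)$. Put $\phi=\phi_0+kt+f$. The gradient bound follows from interior estimates in cylindrical coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Let $\alpha_0$ be the exponent in Lemma \ref{skoda} for $B=1$, with $\beta_0$ in place of $\beta$. Fix $0<\epsilon<\min\{\alpha_0/(8n),\frac12\log2\}$.

\textbf{Step 1:} We reduce to the equation $\omega_\phi^n=\mu$. The function $f=\log(\tilde\omega^n/\mu)$ is pluriharmonic, and $f\leqslant C+n\epsilon\sqrt t$. Apply the maximum principle to $f+\delta\log|w|^2$ on punctured discs transverse to $D$, and let $\delta\downarrow0$. This shows that $f$ is bounded above. So it extends to a psh function on $M$ and is constant. After scaling $\tilde\omega$ we have $\tilde\omega^n=\mu$ and $[\tilde\omega]=[\beta]|_X$ for a K\"ahler form $\beta$ on $M$. By Lemma \ref{ddbar}, $\tilde\omega=\omega_\phi$ for a normalized potential with $|\phi|+|d\phi|_{\cyl}\leqslant Ce^{2\epsilon\sqrt t}$. With Lemma \ref{profilelower} this gives
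\begin{equation}\label{mrange}
c_1T^a\leqslant m(T)\leqslant Ce^{2\epsilon\sqrt T}\qquad\text{for }T\geqslant T_1.
\end{equation}
By Theorem \ref{unique} it suffices to show that $\phi$ is tame.

Call $T$ \emph{good} if $m(T+2\sqrt T)\leqslant2m(T)$. Replacing $T$ by $T+2\sqrt T$ increases $\sqrt T$ by at most $1$. Since $2\epsilon<\log2$, it follows from \eqref{mrange} that there are arbitrarily large good $T$.

\textbf{Step 2:} We show that $\phi\geqslant m(T)/2$ on $\{t=T\}$ when $T$ is large and good. Put $q=m(T)/\sqrt T$ and $v=(\phi-m(T))/q$. By \eqref{mrange}, $q$ is large, so $v$ is $\beta_0$-psh. Since $T$ is good, convexity gives $m'(T+\sqrt T)\leqslant q$. Hence $v\leqslant|t-T|$ on $\{t\leqslant T+\sqrt T\}$. By Lemma \ref{profile}, $v\geqslant-1$ at a point with $|t-T|\leqslant1$. Lemma \ref{skoda} now gives
\[
\int_{\{|t-T|\leqslant1\}}e^{-\alpha_0v}d\mu\leqslant C.
\]
Suppose that $\phi(x)<m(T)/2$ and $t(x)=T$. By the gradient bound, $v\leqslant1-\frac12\sqrt T$ on the $\cyl$-ball of radius $ce^{-2\epsilon\sqrt T}$ around $x$. Therefore $e^{(\alpha_0/2-4n\epsilon)\sqrt T}\leqslant C$, which is false for large $T$.

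\textbf{Step 3:} We show that $m(T)\leqslant CT^a$. Let $\phi_*$ be the potential from Theorem \ref{main}. The difference $\phi-\phi_*$ solves the linear elliptic equation $\ddb(\phi-\phi_*)\wedge\sum_j\omega_\phi^j\wedge\omega_{\phi_*}^{n-1-j}=0$. By the minimum principle, $\min_{\{t=T\}}(\phi-\phi_*)\leqslant(\phi-\phi_*)(o)$ for large $T$. With Step 2, this gives $m(T)\leqslant C_5T^a$ for all large good $T$.

Now let $T$ be any large number. Choose a good $T''>2T$, and let $T'$ maximize $m(x)/x^a$ on $[T,T'']$. If $T'\geqslant T''/2$, the maximum is at most $2^aC_5$, as $m$ is nondecreasing. Otherwise $T'+2\sqrt{T'}\leqslant T''$, and so
\[
m(T'+2\sqrt{T'})\leqslant(1+2/\sqrt{T'})^am(T')\leqslant2m(T').
\]
Then $T'$ is good and the maximum is at most $C_5$. In both cases $m(T)\leqslant2^aC_5T^a$.

It follows from \eqref{slopes} that $m'(T)\leqslant CT^{1/\nu}$. By the lower bound in \eqref{mrange}, every large $T$ is then good. Step 2 gives $\frac12c_1t^a\leqslant\phi\leqslant Ct^a$ for large $t$, so $\phi$ is tame.
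\end{proof}

\begin{proof}[Proof of Corollary \ref{calabi}]
The manifold $M$ is weak Fano \cite[Section 2]{HSVZ}. Thus $H^1(M,\mathcal O(-D))=0$ by Kawamata-Viehweg vanishing, and $D$ is connected. Extend a positively curved metric on $N_D$ to $-K_M$, and multiply it by $e^{-A|S|^2}$ with $A$ large. The curvature is now positive near $D$. Replacing $t$ by $F(t-T)+T+1$ with $T$ large, we get a metric whose curvature $\theta$ is semipositive on $M$ and positive outside a compact set $K\subset X$. So $(M,D)$ is admissible and $\nu=n$.

For $\kk\in H^2_+(X)$, the metric constructed in \cite[Sections 4--6]{Chen} has the form $\beta'+\ddb U$, where $\beta'$ is a smooth closed $(1,1)$-form on $M$ and $U\in C^\infty(X)$. Let $\chi$ have compact support in $X$ and equal $1$ near $K$. Then $\beta'+\ddb(\chi U)+q\theta$ is a K\"ahler form on $M$ for large $q$, so $\kk\in\mathcal K$. Conversely, the class of every K\"ahler form on $X$ lies in $H_+^2(X)$. Hence $\mathcal K=H^2_+(X)$, and the condition on $[\tilde\omega]$ in Theorem \ref{liouville} is automatic.

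At infinity each of Chen's metrics is uniformly equivalent to $\ddb t^{(n+1)/n}$, and so is at most $Ct^{1/n}\cyl$. By Theorem \ref{liouville} it equals $\omega_\kk$. Since $z^{n/2}=\sqrt t$, the classification follows from the same theorem after halving $\epsilon$. Finally, if $|\tilde\omega-\omega|_\omega\to0$, comparing volume forms gives $c=1$. If also $[\tilde\omega]=[\omega]$, then $\tilde\omega=\omega$.
\end{proof}

\section{Discussion and Questions}\label{discussion}

\subsection{Examples}

\begin{example}
Let $D\subset\dP^n$ be a normal hypersurface of degree $n+1$ with canonical singularities. By Theorem \ref{main}, $\dP^n\setminus D$ has a complete Calabi-Yau metric with volume growth of order $\frac{2n}{n+1}$. This applies to every quartic surface with rational double points, such as a Kummer quartic.
\end{example}

\begin{example}
Let $1\leqslant k\leqslant n-1$, and let $M\subset\dP^k\times\dP^{n-k+1}$ be a smooth hypersurface of bidegree $(1,n-k+2)$. Then $-K_M=\mathcal O(k,0)|_M$ is base point free and $\nu=k$. A general $D\in|-K_M|$ is smooth. It is connected, being an ample divisor in $Y\times\dP^{n-k+1}$ for a connected hypersurface $Y\subset\dP^k$. Theorem \ref{main} gives complete Calabi-Yau metrics with volume growth of order $\frac{2k}{k+1}$. For $n=3$ and $k=2$, the divisor is an elliptic K3 surface and the order is $\frac43$.
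\end{example}

\subsection{The growth condition}

\begin{example}\label{counter}
Let $n\geqslant3$, and let $D\subset\dP^n$ be smooth of degree $n+1$, so that $H^2(X,\RR)=0$. Let $\hat M$ be the blow-up of $\dP^n$ along a smooth hyperplane section of $D$. The strict transform $\hat D$ is anticanonical with ample normal bundle $\mathcal O_D(n)$, and $\Omega$ extends to a holomorphic volume form on $\hat X=\hat M\setminus\hat D\supsetneq X$. A metric $\hat\omega$ from Corollary \ref{calabi} on $\hat X$ restricts to an incomplete Ricci-flat metric on $X$ with volume form $\mu$.

In the obvious notation, $\hat\omega\leqslant Ce^{2\hat t}\hat\beta$, while $\hat t\leqslant t+C$ and $\hat\beta\leqslant Ce^t\beta_0$ on $X$. So $\hat\omega\leqslant Ce^{3t}\cyl$, and Theorem \ref{liouville} fails with $e^{3t}$ in place of $e^{\epsilon\sqrt t}$. On $X$ we also have $\hat\beta=\beta+\ddb u$, with $\beta$ a K\"ahler form on $\dP^n$ and $u$ bounded above. Hence the first condition in \eqref{tame} cannot be dropped from Theorem \ref{unique}.
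\end{example}

\begin{question}
Does Theorem \ref{liouville} hold with $e^{\epsilon t}$ in place of $e^{\epsilon\sqrt t}$, for some $\epsilon>0$?
\end{question}

\subsection{The geometry of the end}
Song's construction \cite{Song} suggests that ALE spaces appear far out on the end when $D$ is a surface with rational double points. Our estimates are too coarse to detect them.

\begin{question}
Suppose that $D$ is singular or that $1<\nu<n$. What are the rescaled pointed limits of $(X,\omega_\kk)$ along sequences of points tending to infinity? When is the curvature of $\omega_\kk$ bounded?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ben} A.~O. Benabida, \emph{A Liouville theorem for some asymptotically conical Calabi-Yau manifolds}, arXiv:2606.04213.

\bibitem{BG} O.~Biquard and H.~Guenancia, \emph{Degenerating K\"ahler-Einstein cones, locally symmetric cusps, and the Tian-Yau metric}, Invent. Math. \textbf{230} (2022).

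\bibitem{Bl} Z.~B\l ocki, \emph{Uniqueness and stability for the complex Monge-Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. \textbf{52} (2003), 1697--1701.

\bibitem{Chen} Y.~Chen, \emph{Calabi-Yau metrics of Calabi type with polynomial rate of convergence}, arXiv:2404.18070.

\bibitem{CW} Y.~Chen and C.~Wei, \emph{ALH gravitational instantons and rational surfaces}, arXiv:2609.26439.

\bibitem{CL} T.~C. Collins and Y.~Li, \emph{Complete Calabi-Yau metrics in the complement of two divisors}, Duke Math. J. \textbf{173} (2024), 3559--3604.

\bibitem{CH} R.~J. Conlon and H.-J. Hein, \emph{Asymptotically conical Calabi-Yau manifolds, I}, Duke Math. J. \textbf{162} (2013), 2855--2902.

\bibitem{GZ} V.~Guedj and A.~Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem{GPT} B.~Guo, D.~H. Phong and F.~Tong, \emph{On $L^\infty$ estimates for complex Monge-Amp\`ere equations}, Ann. of Math. \textbf{198} (2023), 393--418.

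\bibitem{HHN} M.~Haskins, H.-J. Hein and J.~Nordstr\"om, \emph{Asymptotically cylindrical Calabi-Yau manifolds}, J. Differential Geom. \textbf{101} (2015), 213--265.

\bibitem{Hein} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. \textbf{25} (2012), 355--393.

\bibitem{HSVZ} H.-J. Hein, S.~Sun, J.~Viaclovsky and R.~Zhang, \emph{Asymptotically Calabi metrics and weak Fano manifolds}, Geom. Topol. \textbf{29} (2025), 2547--2569.

\bibitem{Ho} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Ko} S.~Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. \textbf{180} (1998), 69--117.

\bibitem{LY} P.~Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

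\bibitem{Li1} Y.~Li, \emph{Strominger-Yau-Zaslow conjecture for Calabi-Yau hypersurfaces in the Fermat family}, Acta Math. \textbf{229} (2022), 1--53.

\bibitem{Li2} Y.~Li, \emph{Uniform Skoda integrability and Calabi-Yau degeneration}, Anal. PDE \textbf{17} (2024).

\bibitem{Liu} J.~Liu, \emph{Complete Ricci-flat K\"ahler metrics with prescribed asymptotic cones}, arXiv:2612.13279.

\bibitem{Loj} S.~\L ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES lecture notes, 1965.

\bibitem{Lu} Y.-C. Lu, \emph{Holomorphic mappings of complex manifolds}, J. Differential Geom. \textbf{2} (1968), 299--312.

\bibitem{San} B.~Santoro, \emph{On complete Ricci-flat metrics on open K\"ahler manifolds}, arXiv:1205.1032.

\bibitem{Song} Y.~Song, \emph{Tian-Yau-type metrics from K3 divisors with ADE contractions}, arXiv:2611.34583.

\bibitem{SZ} S.~Sun and R.~Zhang, \emph{A Liouville theorem on asymptotically Calabi spaces}, Calc. Var. Partial Differential Equations \textbf{60} (2021), Paper 103.

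\bibitem{TY} G.~Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. \textbf{3} (1990), 579--609.

\bibitem{Wang} Y.~Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. \textbf{19} (2012), 939--946.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}
\end{document}
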